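\documentclass{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\tA}{\mathsf{A}}
\newcommand{\tB}{\mathsf{B}}
\newcommand{\tC}{\mathsf{C}}

\begin{document}

\title{Special fibers of the Dwork family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every odd degree $n\geq 5$ the Fermat hypersurface is the only smooth fiber of the Dwork family whose motive has complex multiplication. For the mirror quintic we determine all special fibers: away from the Fermat point the motivic Galois group is always $\GSp_4$. These statements concern Galois representations and absolute Hodge classes, and they carry over to Hodge structures under the Hodge conjecture. The proofs rest on an explicit Frobenius structure at the prime $2$.
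\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Dwork family of Calabi-Yau hypersurfaces $X_\psi\subset\mathbb{P}^{n-1}$,
\[
x_1^n+\cdots+x_n^n \,=\, n\,\psi\,x_1\cdots x_n\,,
\]
in odd degree $n\geq 5$. The group $\Gamma=\{\zeta\in\mu_n^n \mid \zeta_1\cdots\zeta_n=1\}$ acts on the fibers. For $\psi^n\neq1$ the invariant part $V_\psi=H^{n-2}(X_\psi)^\Gamma$ is a symplectic motive with Hodge numbers $1,\dots,1$ and rank $n-1$. For $n=5$ it is the middle cohomology of the mirror quintic. B\"onisch, Golyshev and Klemm \cite{BGK} have expressed the periods of the singular quintic $X_1$ through modular forms. Similar descriptions are expected for smooth fibers whose motive is smaller than the generic one, and so one wants to know which fibers these are.

The Fermat fiber $\psi=0$ has complex multiplication (CM). The question of further CM fibers of the quintic was raised by Gukov and Vafa \cite{GV}, see also \cite{dJ}. Fibers whose motive splits are the rank two attractors of \cite{Moore}. Numerical searches produced such points in several families \cite{COES,BKSZ}, but not for the quintic. The Zilber-Pink conjecture predicts that there are finitely many special fibers \cite{BKU}. It is known that only finitely many of bounded degree have a small Galois image \cite{CT}, and that Hodge generic algebraic points are dense \cite{BBU}. These results do not say where the special fibers are.

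Let $G_\psi\subset\GSp(V_\psi)$ be the motivic Galois group with respect to absolute Hodge classes \cite{Deligne}. For all complex $\psi$ with $\psi^n\neq 1$ we prove
\begin{align*}
G_\psi \text{ is commutative} \ &\Longleftrightarrow\ \psi=0 &&\text{for all odd } n\geq5\,,\\
G_\psi\neq\GSp_4 \ &\Longleftrightarrow\ \psi=0 &&\text{for } n=5\,.
\end{align*}
The second line rules out real multiplication, multiplication by imaginary quadratic fields, splittings and symmetric cubes. The Hodge conjecture implies that $G_\psi$ is the Mumford-Tate group, and then the Hodge locus of the mirror quintic is exactly the Fermat point. We do not prove this last assertion unconditionally.

As in \cite{LV}, we turn properties of Galois representations into equations for $p$-adic periods. The use of canonical lifts as an obstruction goes back to \cite{DO}, and it has been related to attractor points in \cite{Fu}. What makes a complete answer possible here is the choice $p=2$. In Section \ref{sec:Frob} we compute the Frobenius structure modulo $2$. It shows that all residue discs but the one around $\psi=0$ are ordinary, and these discs are treated in Section \ref{sec:Ord}. The Fermat disc is treated in Section \ref{sec:Fermat}. For $n=5$ at most two $2$-adic values of $\psi^5$ survive, and in Section \ref{sec:Special} we remove them by a global argument.

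\section{The Frobenius structure at the prime 2}
\label{sec:Frob}

We write $n=2m+1$, $w=n-2$, $\lambda=\psi^{-n}$ and $\theta=\lambda\,d/d\lambda$. Let $\Omega$ be $\psi$ times the usual residue form on $X_\psi$. The de Rham realization descends to the $\lambda$-line, for $\lambda\neq0,1,\infty$ the sections $\Omega,\dots,\theta^j\Omega$ span $\Fil^{w-j}$, and
\begin{equation}\label{eq:PF}
\theta^{n-1}\Omega\,=\,\lambda\prod_{j=1}^{n-1}(\theta+j/n)\,\Omega\,,
\end{equation}
see \cite{Katz}. The product equals $\sum_{i\leq m}c_i\,\theta^i(\theta+1)^i$ with $c_m=1$ and $c_i\in2\Z_2$ for $i<m$. We put
\[
f_j=\theta^j\Omega\quad(j<m)\,,\qquad f_m=(1-\lambda)\,\theta^m\Omega\,,\qquad f_{m+i}=\theta f_{m+i-1}-c_{m-i}\,\lambda\, f_{m-i}\quad(1\leq i\leq m)\,.
\]
Then (\ref{eq:PF}) says that $f_{2m}=0$. In the basis $f_0,\dots,f_w$ the connection has simple poles at $\lambda=0$ and $\lambda=1$. The first residue is regular nilpotent and the second is nilpotent of rank one.

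At the Fermat point we expand $\Omega=\sum_{k\geq1}\xi_k\psi^k$ with horizontal $\xi_k$. Here $\xi_1,\dots,\xi_{n-1}$ is an eigenbasis for the action of $\mu_n$ on $V_0$, we have $\xi_k=0$ for $n\mid k$, and
\begin{equation}\label{eq:Rec}
\xi_{k-n}=R(-k/n)\,\xi_k\qquad\text{with}\qquad R(Y)=(1+Y)^{1-n}\prod_{j=1}^{n-1}(Y+j/n)\,.
\end{equation}
In terms of $e_k=(k-1)!\,\xi_k$ this reads $e_{k+n}=k^ne_k$. The pairing $\langle e_i,e_j\rangle$ vanishes unless $n\mid i+j$, and Griffiths transversality gives $\langle e_i,e_{n-i}\rangle=(-1)^{i-1}\langle e_1,e_{n-1}\rangle$.

\subsection*{Residue discs}
Let $v$ be the valuation with $v(2)=1$, let $W=W(\overline{\F}_2)$ and $K_0=W[1/2]$, and let $\sigma$ be the Frobenius of $K_0$. Congruences are taken in the ring of integers $\mathcal{O}$ of $\mathbb{C}_2$. On the residue discs of the $\lambda$-line we use the coordinates $x=\psi$, $x=\lambda$, $x=1-\lambda$, and $x=\lambda/\lambda_0-1$ for a Teichm\"uller point $\lambda_0\neq0,1$.

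Over $W$ the family is smooth for $\psi^n\not\equiv1,\infty$. At $\psi=\infty$ it becomes semistable after blowing up components of the singular fiber. At $\psi=1$ the nodes have Hessian of odd determinant $n^{2n-3}$, so it becomes semistable after adjoining $\sqrt{x}$ and blowing up the nodes. Crystalline cohomology therefore provides a horizontal Frobenius structure $\Phi$. For the lift $\phi(\lambda)=\lambda^2$ it is analytic on $|1-\lambda|\geq1$. For the lift $x\mapsto x^2$ it is analytic on the disc around $\lambda=1$, in the basis $f_j$.

For each disc let $D$ be the $K_0$-space of horizontal sections, where $\log x$ is allowed around $\lambda=0,1$. It carries a $\sigma$-linear Frobenius $\varphi$ with $\langle\varphi a,\varphi b\rangle=2^w\sigma\langle a,b\rangle$ and a monodromy operator $N$ with $N\varphi=2\varphi N$. We use the comparison theorems of $p$-adic Hodge theory \cite{BO,HK,Tsuji,Bei} in the following form.

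\smallskip
\emph{Let $\psi\in\overline{\Q}_2$ with $\psi^n\neq1$ lie in the disc. Then Fontaine's module $D_{\mathrm{pst}}(V_\psi)\otimes K_0$ is $D$ with its pairing and Frobenius. Its monodromy operator is a non-zero multiple of $N$, and its filtration is obtained by evaluating $\Fil^\bullet$ at $\psi$.}
\smallskip

Here and below $V_\psi$ stands for the $2$-adic realization.

\subsection*{Types of special fibers}
Let $\psi$ lie in a number field or a finite extension of $\Q_2$. We say that $V_\psi$ is \emph{CM} if an open subgroup of the Galois group acts commutatively. The Hodge-Tate weights are distinct, so the commutant $E$ of a small open subgroup is then an \'etale $\Q_2$-algebra of dimension $n-1$. It is stable under taking adjoints.

For $n=5$ suppose that an open subgroup acts through a proper connected reductive subgroup $H\subset\GSp(V_\psi)$. Then we are in one of the following cases.
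\begin{itemize}
\item[$\tA$.] $H$ commutes with a self-adjoint $g$ of trace zero with $g^2\in\Q_2^\times$.
\item[$\tB$.] $H$ commutes with a skew-adjoint $g$ with $g^2\in\Q_2^\times$.
\item[$\tC$.] $H$ normalizes a form $\mathfrak{h}\subset\mathfrak{sp}(V_\psi)$ of the principal $\mathfrak{sl}_2$.
\end{itemize}
Indeed, the absolutely irreducible case is $\tC$. Otherwise there are non-zero $H$-invariants in one of the two summands of the trace zero endomorphisms, and the trace form is non-degenerate on them. Self-adjoint elements of trace zero have scalar square, which gives $\tA$. If there are no such invariants, every invariant skew element has scalar square, which gives $\tB$.

By the comparison theorem, $E$ and $g$ act on $D$, commute with $\varphi$ and $N$, and preserve the filtration. In case $\tC$ we get a $\varphi$-stable principal subalgebra $\mathfrak{h}_D\subset\mathfrak{sp}(D)$. It contains $N$, and the Hodge flag is stable under one of its Borel subalgebras.

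\subsection*{An explicit formula}
Let $A$ be the $2$-adic completion of $\Z_2[\lambda,1/(1-\lambda)]$ and put $\eta=\lambda/(1-\lambda)^2$. The construction in the next proof is in the spirit of Dwork \cite{Dwork}.

\begin{proposition}\label{prop:Frob}
On the Fermat disc we have
\begin{equation}\label{eq:FermatFrob}
\varphi\,\xi_k\in2^w\,\Z_2^\times\,\xi_{2k}\quad(k\geq1)\,,\qquad \varphi\, e_i\in2^{n-1-i}\,\Z_2^\times\,e_{2i\bmod n}\quad(0<i<n)\,.
\end{equation}
For the lift $\phi(\lambda)=\lambda^2$ we have $\Phi f_j=2^{w-j}\sum_iU_{ji}f_i$ with $U\in\mathrm{GL}_{n-1}(A)$. Modulo $2$, the only non-zero entries of $U-1$ are $U_{j,m+i}\equiv\binom{j-m}{i}\eta$ with $0\leq i,j<m$.
\end{proposition}

\begin{proof}
We first find $G\in1+2Y\Z_2[[Y]]$ with
\begin{equation}\label{eq:G}
\frac{G(Y+2)}{G(Y)}\,=\,\frac{R(Y)\,R(Y+1)}{R(Y/2)}\,=\,\prod_{i=1}^m\Big(1-\frac{4\,i^2}{n^2(1+Y)^2}\Big)\,.
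\end{equation}
The logarithm of the right side lies in $4\Z_2[[Z]]$ with $Z=Y(Y+2)$. The polynomials $\frac12((Y+2)^{2i+1}-Y^{2i+1})$ lie in $\Z[Z]$ and are congruent to $Z^i$ modulo $2$, so they form a topological basis of $\Z_2[[Z]]$. Hence the logarithm is $L(Y+2)-L(Y)$ with $L\in2Y\Z_2[[Y]]$, and we take $G=\exp L$.

For a polynomial $P$ put $P_0(Y)=G(Y)P(Y)$ and $P_1(Y)=G(Y)R(Y)P(Y+1)$. Define a linear map $T$ from the de Rham bundle to its pullback by
\[
T\big(P(\theta)\Omega\big)\,=\,\phi^*\big(P_0(2\theta)\Omega\big)+\lambda\,\phi^*\big(P_1(2\theta)\Omega\big)\qquad(\deg P\leq w)\,.
\]
Every $\theta^i\Omega$ is a combination of $\Omega,\dots,\theta^w\Omega$ with coefficients in $\Z_2[1/(1-\lambda)]$. So $T$ converges for $|1-\lambda|\geq1$, $\lambda\neq\infty$.

By (\ref{eq:Rec}) and (\ref{eq:G}) there is a linear map $\tau$ with $\tau\xi_{2k}=G(-2k/n)\xi_k$ for all $k$. Grouping the exponent $2k-n$ with $2k$ gives
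\[
P(\theta)\Omega=\sum_k\big[P(Y)+\lambda R(Y)P(Y+1)\big]_{Y=-2k/n}\,\xi_{2k}\,\psi^{2k}\,.
\]
Thus $T$ agrees with $\tau$ on the Fermat disc, and so it is horizontal everywhere.

Frobenius squares the characters of $\mu_n$, so the horizontal endomorphism $\Phi T$ is diagonal in the basis $\xi_i$. Its characteristic polynomial is constant, and at $\lambda=0$ it commutes with a regular nilpotent matrix. Hence $\Phi T$ is a scalar $\kappa\in\Q_2$. We have $\tau e_{2i\bmod n}\in2^{i-1}\Z_2^\times e_i$, so $\det\tau$ and $\det\varphi$ both have valuation $w(n-1)/2$. This gives $v(\kappa)=w$ and (\ref{eq:FermatFrob}).

It remains to compute $T$ modulo $2$ in the $A$-lattice with basis $2^i\phi^*f_i$. Write $Y^i$ for $\phi^*((2\theta)^i\Omega)$. This is the $i$-th basis vector for $i<m$. Modulo $2$ it is $(1+\lambda)^{-2}$ times that vector for $m\leq i\leq w$, and zero for $i>w$. From $R\equiv Y^m(1+Y)^{-m}$ and $f_{m+i}\equiv(\theta^{m+i}+\lambda(\theta+1)^i\theta^m)\Omega$ we get
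\[
Tf_j\equiv Y^j+\lambda Y^m(1+Y)^{j-m}\quad(j<m)\,,\qquad Tf_{m+i}\equiv(1+\lambda^2)\,Y^{m+i}\,.
\]
This is the matrix in the statement, and it is its own inverse modulo $2$.
\end{proof}

\section{The ordinary discs}
\label{sec:Ord}

In this section $|\lambda|\leq1$ and $\lambda\neq0,1$. We first bring the periods into the normal form familiar from ordinary crystals, cf.\ \cite{Stienstra,BV}. As $p=2$ is smaller than the weight, we derive its integrality directly from Proposition~\ref{prop:Frob}.

\subsection*{A normal form for the periods}
Let $S=W[[x]]$. The operator $\Phi_k=2^{-k(k-1)/2}\wedge^k\Phi$ is integral. Modulo $2$ it fixes $f_{w-k+1}\wedge\dots\wedge f_w$ and kills the other basis vectors.

The same holds around $\lambda=1$, where we use the lift $x\mapsto x^2$. Indeed, the connection is unipotent modulo $2$, so over the completion of $S[1/x]$ the Taylor series comparing the two lifts converges. It is congruent to $1$ because $2^i/i!$ is even for $i\geq1$. The matrix of $\Phi_k$ is thus analytic on the disc and integral on its boundary, and so it has entries in $S$.

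Now $\Phi_k$ contracts the set of lines congruent to that of $f_{w-k+1}\wedge\dots\wedge f_w$. Its fixed line has a $\Phi_k$-invariant generator with the same reduction, since Artin-Schreier equations are solvable in $\overline{\F}_2[[x]]$. This generator is horizontal, because the pullback of differentials is divisible by $2$. The fixed lines are limits of the Pl\"ucker coordinates of flags, so they define a horizontal flag opposite to the Hodge flag. Intersecting the two flags, we find a basis $b_j\in Sf_0+\dots+Sf_j$ with $b_j\equiv f_j \bmod 2$ and
\[
\Phi b_j\in2^{w-j}b_j+\sum_{i>j}S\,b_i\,,\qquad \nabla b_j=\omega_j\,b_{j+1}\,.
\]
Hence $D$ has a basis $d_j$ with $\varphi d_j=2^{w-j}d_j$ such that $b_j=\sum_iu_{ji}d_i$ for a unipotent upper triangular matrix $u$.

We need only the central block of $u$, with indices $m-2,\dots,m+1$. Both flags are self-dual. After a rescaling by $\Z_2^\times$ the block is therefore
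\[
\begin{pmatrix}1&t&I&K\\0&1&t'&J\\0&0&1&t\\0&0&0&1\end{pmatrix}\qquad\text{with}\qquad I+J=t\,t'\,.
\]
In terms of $F=(tI-K)/2$, $\omega=\omega_{m-2}$ and $\omega'=\omega_{m-1}$ we have
\[
dt=\omega\,,\quad dt'=\omega'\,,\quad dI=t'\omega\,,\quad dJ=t\,\omega'\,,\quad dF=I\,\omega\,,\qquad \omega\equiv\frac{d\lambda}{\lambda}\,,\quad\omega'\equiv\frac{d\lambda}{\lambda(1-\lambda)}\pmod2\,.
\]

A subscript $0$ will denote the constant term at $x=0$. Outside the disc around $\lambda=1$ we have $\Phi b_j=2^{w-j}\sum_iU'_{ji}b_i$ with $U'\equiv U \bmod 2$. Hence $\sigma(u_0)_{ji}=2^{i-j}(U'_0u_0)_{ji}$, and induction on $i-j$ gives
\begin{equation}\label{eq:Const}
t_0\in4W\,,\qquad t'_0\equiv2\varepsilon \bmod 4\,,\qquad I_0\equiv4\varepsilon\bmod8\,,\qquad F_0\in8W\,,\qquad\text{where }\ \varepsilon^2\equiv\eta_0\bmod 2\,.
\end{equation}

An endomorphism that commutes with $\varphi$ is diagonal in the basis $d_j$, with entries in $\Q_2$. If it preserves the filtration, it commutes with $u$. In case $\tC$ the algebra $\mathfrak{h}_D$ is graded by slopes. Then $u$ is the exponential of a multiple of a superdiagonal matrix with entries in $\Q_2$. So we obtain the following equations:
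\begin{equation}\label{eq:Cond}
\begin{aligned}
\text{CM or }\tA&:\quad t=I=J=0\,,\\
\tB&:\quad t'=0\,,\quad 3F=tI\,,\\
\tC&:\quad t,t'\text{ are dependent over }\Q_2\,,\quad 2I=tt'\,,\quad 3F=tI\,.
\end{aligned}
\end{equation}

If $v(x)=2^{-k}$ and $l_i=2^k\nu_i$, the monomial $x^{l_d}/(l_1\cdots l_d)$ has valuation $\nu_d-\sum_iv(\nu_i)-dk$. We call $\nu_d-\sum_i v(\nu_i)$ the \emph{size} of $(\nu_1,\dots,\nu_d)$. Suppose that $2^j\leq\nu_d<2^{j+1}$. The three largest valuations of elements of $\Z[1/2]\cap(0,\nu_d]$ are $j,j-1,j-2$ if $\nu_d<3\cdot2^{j-1}$, and $j,j-1,j-1$ otherwise. It follows that strictly increasing tuples with $d\leq3$ have size at least $1$, with equality exactly for
\begin{equation}\label{eq:Sizes}
(1),\ (2)\,;\qquad(1,2),\ (2,4)\,;\qquad(1,2,4),\ (2,3,4)\,.
\end{equation}
All other strictly increasing pairs have size at least $2$.

\subsection*{The discs with $\boldsymbol{\lambda_0\neq0,1}$}
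Write $\omega=\sum_{l\geq1}a(l)x^l\,dx/x$, and likewise $\omega'$ with coefficients $a'(l)$. With $\mu=\lambda_0/(1+\lambda_0)$ we have $a(l)\equiv1$ and $a'(l)\equiv1+\mu^l$ modulo $2$. In particular
\begin{equation}\label{eq:Unit}
a'(2^k)+a'(2^{k+1})\,\equiv\,\eta_0^{2^k}\,\not\equiv\,0\pmod 2\,.
\end{equation}
In every case of (\ref{eq:Cond}) a primitive $\Z_2$-combination of $t$ and $t'$ vanishes at $x$. Its constant term lies in $2W$, and its coefficient of $x^{2^j}$ has valuation $-j$. The Newton polygon shows that $v(x)=2^{-k}$ with $k\geq0$, or that $v(x)\geq2$.

Suppose that $v(x)=2^{-k}$ and put $x^{2^k}=2y$. We expand $t,I,F$ into iterated integrals and use (\ref{eq:Const}) and (\ref{eq:Sizes}). Up to terms of valuation greater than $1$ we get
\[
2^kt=2(y+y^2)\,,\qquad 4^kI=2\big(a'(2^k)y^2+a'(2^{k+1})y^4\big)\,,\qquad 8^kF=2\big(a'(2^k)+a'(2^{k+1})\big)y^4\,.
\]
By (\ref{eq:Unit}) we have $v(F)=1-3k<v(tI)$, which excludes $\tB$ and $\tC$. If $t=0$, then $y$ has residue $1$, and (\ref{eq:Unit}) gives $I\neq0$. This excludes CM and $\tA$.

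Suppose that $v(x)\geq2$. Then $t'\equiv2\varepsilon\bmod4$ and $I\equiv4\varepsilon\bmod8$ with a unit $\varepsilon$, so only $\tC$ is possible. In that case $2I=tt'$ gives $t\equiv4\bmod8$, and $t'/t\in\Q_2$ gives $\varepsilon\equiv1$. Thus $\lambda_0^2+\lambda_0+1=0$, and the reduction of our fiber is defined over $\F_4$.

Its Frobenius eigenvalues are $\alpha,4\beta,16/\beta,64/\alpha$ with $\alpha,\beta\in\Z_2^\times$. A power of Frobenius normalizes $\mathfrak{h}_D$, so $\alpha=\pm\beta^3$. To find the trace we use the toric model
\begin{equation}\label{eq:Toric}
x_1+\dots+x_5=1\,,\qquad x_1\cdots x_5=z\qquad(z=\lambda/5^5)
\end{equation}
of $X_\psi/\Gamma$. It has $((q-1)^4-1)/q-\operatorname{tr}(\mathrm{Frob}_q\mid V_\psi)$ points over $\F_q$, see \cite{Wan}. For $q=4$, the multiplicities of $1,z,z^2$ among the $x_i$ must be $(3,0,2)$ or $(1,4,0)$. This gives $15$ points and trace $5$. Hence $a=\beta+4/\beta$ is a root of $a^3-8a-5$ or of $a^3-16a+5$. Both cubics are irreducible over $\Q$. On the other hand $4a$ and $\alpha+64/\alpha$ are the roots of a rational quadratic polynomial. So $\tC$ is impossible too.

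\subsection*{The disc around $\boldsymbol{\lambda=0}$}
Here $N$ is regular nilpotent, which leaves only $\tC$. On both singular discs $N$ lowers slopes by one. Hence $\partial u/\partial\log x=uN'$, where $N'$ is the superdiagonal matrix of residues of the $\omega_j$.

Choose $c\in W^\times$ such that $\omega'-c\,\omega$ has no residue. This form is congruent to $dx/(1-x)$, so all its coefficients are units. The functions
\[
\tilde t=t'-ct\,,\qquad\tilde I=I-ct^2/2\,,\qquad\tilde F=F-ct^3/6
\]
contain no logarithms, and they satisfy $d\tilde I=\tilde t\,\omega$ and $d\tilde F=\tilde I\,\omega$. Thus $\tilde t_0=\tilde I_0=0$, and $\tilde F_0\in W$ by (\ref{eq:Const}).

Since $N\in\mathfrak{h}_D$, case $\tC$ forces $\tilde t=\tilde F=0$. The first equation gives $v(x)=2^{-k}$ for some $k\geq 0$. Now $\tilde F-\tilde F_0$ is a sum over weakly increasing triples. Among these $(4,4,4)$ is the only one of minimal size $-2$, and its coefficient is a unit. So $\tilde F\neq0$.

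\subsection*{The disc around $\boldsymbol{\lambda=1}$}
Here $N$ has rank one and maps $d_{m-1}$ to a multiple of $d_m$. This leaves only $\tA$, so $n=5$. The functions $t$ and $J$ contain no logarithms, and $dJ=t\,\omega'$ gives $t_0=0$. From the integrality of $\Phi b_1$ we get $\sigma J_0-4J_0\in W$, hence $J_0\in W$. From $\Phi b_2\equiv0\bmod2$ we get $t^\sigma(x^2)-2t(x)\in2xS$. By Dwork's lemma $X=1-\exp t$ lies in $S$, and it is a coordinate on the disc.

Write $\omega'=\sum_{l\geq0}a'(l)X^l\,dX/X$ with $a'(l)\in W$ and $a'(0)\equiv1$. Then
\[
t=-\sum_{l>0}\frac{X^l}{l}\,,\qquad J=J_0-\sum_{0<l_1\leq l_2}a'(l_2-l_1)\,\frac{X^{l_2}}{l_1\,l_2}\,.
\]
If $t=0$, then $1-X$ is a root of unity of order $2^{k+1}$ and $v(X)=2^{-k}$. Suppose that $k\geq1$ and put $X^{2^k}=2y$. Reducing $2^kt=0$ modulo $4$ gives $y+y^2\equiv X^{2^{k-1}}\bmod2$. Hence $v(y-1)=1/2$ and $(y+y^2)^2\equiv2y\bmod4$. The weakly increasing pairs of size less than $2$ are $(1,1),(2,2),(4,4),(1,2),(2,4)$. So modulo $4$ we have
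\[
-4^kJ\,\equiv\,a'(0)(2y+y^2+y^4)+2a'(2^k)y^2+2a'(2^{k+1})y^4\,\equiv\,2\big(y+a'(2^k)+a'(2^{k+1})\big)\,.
\]
This is non-zero because $y\notin W+2\mathcal{O}$. Only the point $X=2$ remains. We have proved the following.

\begin{proposition}\label{prop:Ord}
For $|\lambda|\leq1$ and $\lambda\neq0,1$ the representation $V_\psi$ is not CM. For $n=5$ the cases $\tB$ and $\tC$ do not occur, and $\tA$ occurs for at most one such $\lambda$. At this point $v(1-\lambda)=1$ and $g^2$ is a square in $\Q_2$.
\end{proposition}

\section{The Fermat disc}
\label{sec:Fermat}

In this section $r=v(\psi)$ satisfies $0<r<\infty$.

\subsection*{Arbitrary odd degree}

\begin{proposition}\label{prop:CM}
If $r\geq2$, every endomorphism of $D$ that commutes with $\varphi$ and preserves the filtration at $\psi$ is a scalar. If $n\geq7$, then $V_\psi$ is not CM for any $r$.
\end{proposition}

\begin{proof}
Let $r\geq2$ and let $g=(g_{ij})$ be a non-scalar endomorphism of this kind, written in the basis $e_1,\dots,e_{n-1}$. By (\ref{eq:FermatFrob}) we have $v(g_{2i,2j})=v(g_{ij})-(i-j)$, with subscripts read modulo $n$. Call $v(g_{ij})-(i-j)$ the weighted valuation. Off the diagonal, the ordinary and the weighted valuation then have the same minimum $\mu$. The ordinary one can attain it only for $i<j$, and the weighted one only for $i>j$. Let $\delta=\min v(g_{ii}-g_{jj})$.

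The Hodge flag at $\psi$ is given by the vectors $\sum_a\psi^ae_{j+a}/a!$. Their matrix is $1+Z$, where $Z$ has weighted valuation at least $r-1$, with equality at every entry $(j+1,j)$. The matrix $g+(1+Z)^{-1}[g,Z]$ is upper triangular. So for $i>j$ the weighted valuation of $g_{ij}+(g_{ii}-g_{jj})Z_{ij}$ exceeds $\min(\mu,\delta+r-1)$. It follows that $\mu=\delta+r-1$, and that $g_{j+1,j}$ has weighted valuation $\mu$ whenever $v(g_{j+1,j+1}-g_{jj})=\delta$.

For such $j$ the position $(2j+2,2j)$ must lie above the diagonal, which forces $j=m$. Therefore $v(g_{11}-g_{mm})>\delta$ and $v(g_{22}-g_{2m,2m})=\delta$. This contradicts $g_{2i,2i}=\sigma g_{ii}$ and proves the first assertion.

Now suppose that $V_\psi$ is CM. Let $\ell$ run through representatives of the $n-1$ eigenlines of $E$ in $D^*\otimes\overline{K}_0$. Extend $\sigma$ to $\overline{K}_0$. Then $\ell\mapsto\ell^-=\sigma^{-1}\ell\varphi$ permutes these lines, and the pairing defines an involution $\ell\mapsto\ell^*$ of them which commutes with this permutation. At each of the $e$ conjugates of $\psi$ over $K_0$, the functions $\ell(\Omega)$ vanish to the orders $0,1,\dots,w$. The orders for $\ell$ and $\ell^*$ add up to $w$.

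Put $\nu_\ell(\rho)=\min_k\,(v(\ell\xi_k)+k\rho)$. For odd $k$, equation (\ref{eq:Rec}) gives $\xi_k\in(n-1)!\,\Z_2\,\xi_{k+n}$, and $v((n-1)!)>n/2$. So for $\rho\leq1/2$ only even exponents attain the minimum. By (\ref{eq:FermatFrob}) these are twice the minimizing exponents of $\ell^-$ at $2\rho$, and $\nu_\ell(\rho)=\nu_{\ell^-}(2\rho)-w$. With $d=w(w+1)/2=v(\det\varphi)$, the concave function $\nu=\sum_\ell\nu_\ell$ therefore satisfies
\begin{equation}\label{eq:Jensen}
\nu(2\rho)-\nu(\rho)=d\qquad(\rho\leq1/2)\,.
\end{equation}
Its slope at $\rho$ counts the zeros of $\prod_\ell\ell(\Omega)$ of valuation at least $\rho$. These include the origin and $ed$ zeros of valuation $r$. If $r>1$, then (\ref{eq:Jensen}) with $\rho=1/2$ gives $e=1$. So $r\geq2$, which we have excluded.

Let $r\leq1$. Let $k_\ell/r$ and $(k_\ell+j_\ell)/r$ be the smallest and the largest minimizing exponent of $\ell$ at $r$. Concavity and (\ref{eq:Jensen}) at $\rho=r/2$ give
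\[
k_\ell+j_\ell\leq2k_{\ell^-}\,,\qquad e\,r\,d\,\leq\,\sum_\ell j_\ell\,\leq\,\frac12\sum_\ell(k_\ell+j_\ell)\,\leq\,d\,.
\]
As $er$ is a positive integer, equality holds throughout. In particular $er=1$, and the conjugates of $\psi$ are the only zeros of valuation $r$. Thus $j_\ell+j_{\ell^*}=w$. Going around a cycle of $\ell\mapsto\ell^-$ we obtain
\begin{equation}\label{eq:kj}
k_\ell+j_\ell=2k_{\ell^-}\,,\qquad k_\ell+k_{\ell^*}=w\,.
\end{equation}
Choose $h$ with $1/2<2^hr\leq1$. All minimizing exponents at $r$ are divisible by $2^h$, so $2^h\mid ew$. Since $w$ is odd, $e=2^h$. Hence $k_\ell\geq1$ and $j_\ell\geq0$ are integers.

We compute them for the eigenfunctional $\ell_1=\langle\,\cdot\,,\Omega(\psi)\rangle$. Let $s_2$ denote the binary digit sum. For $v(x)=v(y)=1$, the term $x^ay^b$ of $\langle\Omega(x),\Omega(y)\rangle$ has valuation $s_2(a-1)+s_2(b-1)+v\langle e_a,e_b\rangle$ up to a constant. We normalize so that $v\langle e_1,e_{n-1}\rangle=0$.
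\begin{itemize}
\item[-] For $a+b=n$ the valuation is at least $s_2(w)$, with equality for $a=1$ and $a=n-1$.
\item[-] For $a+b=2n$ with $a,b$ even it is at least $s_2(w)+2$.
\item[-] In all other cases $e_{k+n}=k^ne_k$ shows that it is at least $n$.
\end{itemize}
For $v(x)=v(y)=r$ the minimizing pairs $(a,b)$ are multiplied by $2^h$, as before. Since $a$ determines $b$, nothing cancels when we put $y=\psi$. So $(k_{\ell_1},j_{\ell_1})=(1,w)$.

Now run backwards through the cycle of $\ell_1$, and let $\ell$ be the first predecessor with $(k_\ell,j_\ell)\neq(1,1)$. By (\ref{eq:kj}) it has $k_\ell+j_\ell=2$, so $(k_\ell,j_\ell)=(2,0)$. Then $\ell(\Omega)$ does not vanish at $\psi$, and hence $\ell=\ell_1^*$. The second equation in (\ref{eq:kj}) gives $w=3$, that is, $n=5$.
\end{proof}

\subsection*{The quintic}
Let $n=5$. On the $\Q_2$-span of the $\xi_i$, Frobenius permutes four lines cyclically and has determinant $64$. So the vectors $\epsilon_j=2^{-3j/2}\varphi^j\xi_1$ satisfy $\epsilon_{j+4}=-\epsilon_j$. We declare $\epsilon_0,\dots,\epsilon_3$ to be orthonormal and let $\sigma$ fix $\sqrt2$. By (\ref{eq:Rec}) and (\ref{eq:FermatFrob}), the valuation $h(l)$ of $\xi_l$ satisfies
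\[
h(1)=0\,,\qquad h(2l)=h(l)-\tfrac32\,,\qquad h(l)=h(l+5)+v\big((l+1)(l+3)\big)\quad(l\text{ odd})\,.
\]
Induction gives $h(l)\geq-\frac32\lfloor\log_2l\rfloor$, with equality for $l\leq4$. Hence $h(i+5l)\geq h(i)-3l$ for $1\leq i\leq4$.

Let $k\geq0$ be minimal with $s=2^kr>3/5$. We collect the exponents modulo $5$ and write
\[
\Omega(\psi)=\sum_{i=1}^4(1+\delta_i)\,\xi_{2^ki}\,\psi^{2^ki}\,.
\]
The exponents divisible by $2^k$ contribute terms of valuation at least $5s-3$ to $\delta_i$. For $j<k$ and odd $l$, the valuation of the term with exponent $2^jl$ exceeds that of the term with exponent $2^j(l+5)$ by $v((l+1)(l+3))-5s/2^{k-j}$. This has two consequences.
\begin{itemize}
\item[-] We have $v(\delta_i)>0$, except that for $s=6/5$ we only get $v(\delta_3),v(\delta_4)\geq0$.
\item[-] If $s=1$ and $k\geq1$, then $v(\delta_1),v(\delta_2)>1$ and $v(\delta_4)=1/2$.
\end{itemize}
We shift the index of the $\epsilon_j$ by $k$ and drop the factor $2^{-3k/2}$. The coordinates $\Omega_0,\Omega_1,\Omega_2,\Omega_3$ of $\Omega$ then belong to $i=1,2,4,3$, and they have the valuations
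\[
s\,,\qquad 2s-\tfrac32\,,\qquad 4s-3\,,\qquad 3s-\tfrac32\,.
\]
For $s=6/5$ the last two are only lower bounds, which is all that we will use.

\begin{proposition}\label{prop:Quintic}
For $n=5$ the cases $\tB$ and $\tC$ do not occur on the punctured Fermat disc, and $\tA$ occurs for at most one $\lambda$. At this point $v(\lambda)=-5$ and $g^2$ is not a square in $\Q_2$.
\end{proposition}

\begin{proof}
A $\varphi$-invariant $\chi\in\mathfrak{sp}(D)$ corresponds to the symmetric form $Q=\langle\chi\,\cdot\,,\cdot\,\rangle$ with
\[
Q(\epsilon_j,\epsilon_j)=\sigma^ja\,,\qquad Q(\epsilon_j,\epsilon_{j+1})=\sigma^jb\,,\qquad Q(\epsilon_j,\epsilon_{j+2})=\sigma^jc\,.
\]
Here $a$, $b/\sqrt2$ and $c$ lie in the unramified quartic extension of $\Q_2$, and $\sigma^2c=-c$. These forms make up a space of dimension $4+4+2$ over $\Q_2$. We write $Q(\Omega,\Omega)=Q_a+Q_b+Q_c$ accordingly, and note that $v(Q_c)\geq v(c)+5s-2$.

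In each of our three cases there is a three-dimensional space $\mathcal{Z}$ of such forms with $Q(\Omega,\Omega)=0$, for which $\chi$ has eigenvalues $\pm\mu,\pm\mu$ or $\pm\mu,\pm3\mu$. In case $\tA$ we take elements that anticommute with $g$. In case $\tB$ we take those that commute with $g$ and satisfy $\operatorname{tr}(g\chi)=0$. In case $\tC$ we take $\mathfrak{h}_D$. These spaces are spanned by $\varphi$-invariants because $\mathfrak{sp}(D)$ has slope zero.

Fix a unit $c_*$ with $\sigma^2c_*=-c_*$ and residue in $\F_4\smallsetminus\F_2$. If $v(a),v(b)>v(c)$, the eigenvalues of $\chi$ are proportional to $\pm c,\pm\sigma c$ to leading order. Hence
\begin{equation}\label{eq:Star}
\text{no element of $\mathcal{Z}$ has $c\in\Q_2^\times c_*$ and $v(a),v(b)>v(c)$.}
\end{equation}

\emph{Step 1: $r$ is an integer.} Suppose first that $s\neq\frac34,1,\frac32$, and take $0\neq Q\in\mathcal{Z}$ with $c=0$. Both $Q_a$ and $Q_b$ have a single leading term. Modulo $\Z$, the pair $(v(Q_a),v(Q_b))$ is
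\[
(8s,6s)\,,\quad(4s,6s)\,,\quad(4s,3s)\,,\quad(2s,3s)\qquad\text{on}\qquad(\tfrac35,\tfrac34)\,,\quad(\tfrac34,1)\,,\quad(1,\tfrac32)\,,\quad(\tfrac32,\infty)\,,
\]
respectively. So $Q_a+Q_b=0$ forces $s$ to be an integer greater than $1$, and then $k=0$.

Suppose that $s=\frac34$ or $s=\frac32$. Two adjacent coordinates have the least valuation $\rho$. We have $v(Q_a)=v(a)+2\rho$, unless the leading digit of $a$ takes one particular non-zero value. Restrict $a$ to a three-dimensional subspace which avoids this digit, and restrict $c$ to $\Q_2c_*$. The resulting space has dimension $8$, so it contains some $0\neq Q\in\mathcal{Z}$. The valuations $v(Q_a)$ and $v(Q_b)=v(b)+2\rho+1$ differ modulo $\Z$. Both are therefore at least $v(Q_c)\geq v(c)+2\rho+\frac74$. This contradicts (\ref{eq:Star}).

Suppose that $s=1$ and $k\geq1$. The units $X=\Omega_0/(\sqrt2\,\Omega_1)$ and $Y=\Omega_2/(\sqrt2\,\Omega_1)$ satisfy $v(X^2Y-1)=1/2$. So they do not both lie in $W+2\mathcal{O}$. For $b=\sqrt2\,b'$ with a unit $b'$ we have
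\[
Q_b/\Omega_1^2\equiv4\,\big(b'X+\sigma(b')Y\big)\bmod8\,,\qquad Q_a/\Omega_1^2\in\sigma(a)(1+2\mathcal{O})\,.
\]
At most one residue of $b'$ gives $b'X+\sigma(b')Y\in W+2\mathcal{O}$, since two such relations could be solved for $X$ and $Y$. Restrict $b'$ to a three-dimensional subspace which avoids this leading digit, and restrict $c$ to $\Q_2c_*$. Again this space contains some $0\neq Q\in\mathcal{Z}$. If $b\neq0$, then
\[
v(c)+2\,\leq\, v\big((Q_a+Q_b)/\Omega_1^2\big)\,<\,v(b')+3\,.
\]
Hence $v(b)>v(c)$, and then also $v(a)>v(c)$. This contradicts (\ref{eq:Star}).

So $k=0$ and $r\in\Z$. Put $\vartheta=\psi\,d/d\psi$. For an integer-valued polynomial $P$ we have
\begin{equation}\label{eq:Approx}
P(\vartheta)\Omega=\sum_{i=1}^4\big(P(i)+O(4)\big)\,\xi_i\psi^i\,,
\end{equation}
where the errors are $4$ times restricted power series in $\psi/2$ over $\Z_2$. We write $T_{ij}=Q(\xi_i,\xi_j)\psi^{i+j}$.

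\emph{Step 2: case $\tC$.} Take $0\neq Q\in\mathcal{Z}$ with $c=0$. Exactly one $T_{ii}$ has least valuation, or all are zero. Off the diagonal we have $v(T_{ij})\geq v(T_{12})$, and equality is possible only for $T_{24}$. So $Q(\Omega,\Omega)=0$ gives $v(T_{ii})>v(T_{12})$ for all $i$. Then $3T_{12}$ is the only leading term of $Q(\Omega,\vartheta\Omega)$. But $Q(\Omega,\vartheta\Omega)=0$, because $\mathfrak{h}_D\Omega\subset\Fil^2$.

In the remaining cases $r=1$ by Proposition \ref{prop:CM}. From now on $Q=\langle g\,\cdot\,,\cdot\,\rangle$. With the integers $\alpha=v(a)+1$, $\beta=v(b)+\frac32$ and $\gamma=v(c)+2$, which may be infinite, the valuations are as follows:
\[
\begin{array}{cccccc}
T_{22}&T_{11},T_{44}&T_{33}&T_{12},T_{24}&T_{13},T_{34}&T_{14},T_{23}\\ \hline
\alpha&\alpha+1&\alpha+2&\beta&\beta+1&\gamma
\end{array}
\]

\emph{Step 3: case $\tB$.} The form $Q$ vanishes on $\Fil^2$. From $Q(\Omega,\Omega)=0$ we get $\alpha>\min(\beta,\gamma)$. From $Q(\Omega,\vartheta\Omega)=0$ we then get $v(T_{12}+T_{14}+T_{23})>\min(\beta,\gamma)$. Thus $\gamma\leq\beta$.

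If $\gamma=\beta$, then $c/\sigma c\not\equiv1$ and $v(a),v(b)>v(c)$, so $g^2$ is not a scalar. If $\gamma<\beta$, then $v(T_{14}+T_{23})>\gamma$, and $Q(\Omega,\Omega)=0$ gives $\alpha\geq\gamma+2$. But then
\[
Q\big((\vartheta-2)\Omega,(\vartheta-2)\Omega\big)\equiv-4T_{14}\not\equiv0\pmod{2^{\gamma+3}}\,.
\]

\emph{Step 4: case $\tA$.} Now $Q$ is alternating. It is described by $b$ and $c$ as before, with $\sigma c=-c$. The diagonal entries of $g$ satisfy $\sigma g_{11}=g_{22}=-g_{11}$. Hence $g_{11}\in\sqrt5\,\Q_2$ and $T_{23}=3T_{14}$. We have $Q(\Omega,\Fil^1)=0$. Applying this to $\vartheta\Omega$ and $\binom{\vartheta-2}{2}\Omega$ gives
\[
T_{12}+2T_{13}+2T_{24}+T_{34}+6T_{14}\,\equiv\,-T_{12}-T_{13}+T_{24}+T_{34}\,\equiv\,0\pmod{2^{2+\min(\beta,\gamma)}}\,.
\]
The first congruence forces $\beta=\gamma+1$, that is, $v(b)=v(c)+\frac32$. We scale $g$ so that $g_{11}=\sqrt5$. Then $g^2\equiv5\bmod8$, which is not a square.

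For uniqueness put $\psi=2y$ and $b=2^{v(b)}b'$. By (\ref{eq:Approx}) the two equations take the exact form
\[
b'+y^2=2H_1\,,\qquad b'+\sigma(b')\,y^3=2H_2\,.
\]
Here $H_1,H_2$ are fixed affine functions of the $\sigma^jb'$, whose coefficients are restricted power series in $y$ over $W$. On residues these equations give $y^5=1$. Multiplying $\psi$ by a fifth root of unity does not change $\lambda$, so we may assume that $y$ and $b'$ have residue $1$. Suppose that there are two solutions, and let $\rho>0$ be the least valuation of the differences $\Delta b'$ and $\Delta y$. The first equation gives $v(\Delta b')>\rho$, and the second then gives $v(\Delta y)>\rho$. This is a contradiction.
\end{proof}

\section{Determination of the special fibers}
\label{sec:Special}

We now let $\psi\in\mathbb{C}$ with $\psi^n\neq0,1$, and view $V_\psi$ as a $2$-adic representation of the absolute Galois group of $\Q(\psi)$. For transcendental $\psi$ its image contains the monodromy group, which is Zariski dense in $\mathrm{Sp}_{n-1}$ by \cite{BH}. So in the proofs we may assume that $\psi$ is algebraic.

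For $n=5$ we need two facts about the model (\ref{eq:Toric}), which defines $V_\psi$ over $\Q(z)$. First, the proper faces of its Newton polytope are unimodular simplices. The hypersurface is therefore non-degenerate over $\Z[1/2,z,1/(z(1-5^5z))]$, also in characteristic $5$, and $V$ is a lisse sheaf over this ring. Abhyankar's lemma now describes inertia. If $p$ is odd and $v_p(z)>0$, it contains a regular unipotent element. If $p\nmid10$ and $v_p(1-5^5z)>0$, it contains a transvection.

Second, the reduction of $V$ modulo $2$ is the sum zero part of the permutation module $\F_2^5$ on the roots of
\begin{equation}\label{eq:Trinomial}
u^5-Zu+4Z\,,\qquad Z=1/z=(5\psi)^5\,.
\end{equation}
Indeed, the covering $Z=u^5/(u-4)$ has a $4$-cycle, a $5$-cycle and a transposition as its monodromy at $z=0,\infty,5^{-5}$. So both local systems have the coprime characteristic polynomials $(T+1)^4$ and $(T^5-1)/(T-1)$ at $0$ and $\infty$, and a pseudo-reflection at the third point. They are geometrically isomorphic by Levelt's theorem \cite[Theorem 3.5]{BH}, whose proof works over any field. Already $A_5$ acts absolutely irreducibly, and $\F_2^\times$ is trivial. Hence the isomorphism is unique and descends to $\Q$.

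\begin{theorem}\label{thm:Quintic}
Let $n=5$ and $\psi^5\neq0,1$. Then no open subgroup of the Galois group acts on $V_\psi$ through a proper reductive subgroup of $\GSp_4$. In particular $G_\psi=\GSp_4$.
\end{theorem}

\begin{proof}
The group $G_\psi$ is reductive, and an open subgroup acts through $G_\psi(\Q_2)$ by \cite{Deligne}. So it suffices to prove the first assertion. By Propositions \ref{prop:Ord} and \ref{prop:Quintic}, only case $\tA$ can occur. According to whether $g^2$ is a square or not, every embedding $\Q(z)\to\overline{\Q}_2$ sends $\lambda$ to the single point left by the one or the other proposition. Hence $z\in\Q$. We have $Z\equiv3\bmod4$ in the first case and $v(Z)=5$ in the second. Since $g$ does not commute with a regular unipotent element, $Z$ is an integer.

The self-adjoint endomorphisms of trace zero have the Hodge-Tate weight $0$ with multiplicity one. So the full Galois group sends $g$ to $\pm g$. If $g^2$ is a square, the sign is trivial, because the two eigenplanes have different Hodge-Tate weights.

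Over $\Q_2$ the polynomial (\ref{eq:Trinomial}) has a root $u_0$ with $v(u_0)=2$, and the remaining quartic factor is irreducible and totally ramified. For $v(Z)=5$ this follows from the Newton polygon. For $Z\equiv3\bmod4$ the factor is congruent to $u^4-Z$ modulo $4$, so it is Eisenstein in $u-1$.

We claim that (\ref{eq:Trinomial}) is reducible over $\Q$. If $g^2$ is a square, this holds because a $5$-cycle acts irreducibly on $\F_2^4$. Otherwise the discriminant $2^8Z^4(5^5-Z)$ is $5$ times a $2$-adic square. The local Galois group then has order divisible by $8$, so a transitive global Galois group would be $S_5$. But a subgroup of index at most two commutes with $g$, and so it is not absolutely irreducible modulo $2$. This proves the claim.

Thus $u_0$ is an integer. As $Z=u_0^5/(u_0-4)$ is integral, $u_0-4$ divides $4^5$. Its valuation is $10-v(Z)$. This gives $u_0=4\pm2^{10}$ or $u_0=4\pm2^5$, and we are left with
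\[
Z=255^5\quad(g^2\text{ a square})\,,\qquad Z=14^5\ \text{ or }\ 18^5\quad(g^2\text{ not a square})\,.
\]
In the last two cases $\lambda\equiv1$ modulo $3$ and modulo $13$, respectively. So $g$ commutes with a transvection and has an eigenvalue in $\Q_2$, which is impossible. In the first case $\psi=51$, and $X_\psi$ reduces modulo $3$ to the Fermat quintic. Frobenius at $3$ permutes the four eigenlines of $\mu_5$ cyclically, so its characteristic polynomial is $T^4+3^6$. The eigenplanes of $g$ would factor it as $(T^2-aT+27)(T^2+aT+27)$ with $a\in\Q_2$. This requires $a^2=54$, which is again impossible.
\end{proof}

\begin{theorem}
Let $n\geq5$ be odd and $\psi^n\neq0,1$. Then no open subgroup of the Galois group acts commutatively on $V_\psi$. In particular, the Fermat hypersurface is the only smooth fiber for which $G_\psi$ is commutative.
\end{theorem}

\begin{proof}
For $n\geq7$ we choose any place above $2$ and apply Propositions \ref{prop:Ord} and \ref{prop:CM}. For $n=5$ we apply Theorem \ref{thm:Quintic}. For $\psi=0$ the group $G_\psi$ commutes with $\mu_n$, which acts with distinct characters.
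\end{proof}

\begin{corollary}
Let $n=5$ and let $\psi$ be algebraic with $\psi^5\neq0,1$. If $\Q(\psi^5)$ contains no CM field, for instance if it has a real place, then the Galois image is open in $\GSp_4(\Q_2)$. The Tate conjecture then holds for all tensor powers of $V_\psi$.
\end{corollary}

\begin{proof}
Consider the Zariski closure of the Galois image over $\Q(z)$. By Theorem \ref{thm:Quintic} it is $\GSp_4$, unless it has a non-trivial unipotent radical $\mathcal{U}$. In that case $V'=V^{\mathcal{U}}\cap(V^{\mathcal{U}})^\perp$ is a non-zero isotropic subrepresentation. Its determinant is a Hodge-Tate character. By the assumption on $\Q(z)$ it is a power of the cyclotomic character up to finite order \cite{Serre}. Purity now shows that $V'$ is a plane whose Hodge degrees add up to $3$. But a Lagrangian plane has one degree in $\{0,3\}$ and one in $\{1,2\}$. So the image is Zariski dense, and hence open. Its invariant tensors are generated by the intersection pairing.
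\end{proof}

\section{Outlook}

\subsection*{Hodge classes}
Our arguments see only classes that are fixed by an open subgroup of the Galois group. To determine the Hodge locus of the mirror quintic unconditionally, it remains to show that Hodge classes on tensor powers of $V_\psi$ have this property.

\subsection*{Other degrees}
For odd $n\geq7$ we expect that $G_\psi=\GSp_{n-1}$ for all $\psi\neq0$, but we have only excluded complex multiplication. For even $n$ the prime $2$ is a prime of bad reduction, and Section \ref{sec:Frob} does not apply.

\subsection*{Other hypergeometric families}
Modulo $2$, the Picard-Fuchs operator of the mirror of the intersection of two cubics has the same shape as (\ref{eq:PF}). The attractor point found for this family in \cite{BKSZ} is $\lambda=-1/8$. It lies in the residue disc at infinity, as Section \ref{sec:Ord} suggests it should.

\end{document}
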